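\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\spr}{sp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\title[Uniform Bounds for Finsler Billiards]{Uniform Bounds on the Number of Reflections in Semi-Dispersing Finsler Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a locally uniform bound on the number of reflections in a nondegenerate semi-dispersing billiard on any Finsler manifold, extending the Riemannian theorem of Burago, Ferleger and Kononenko. We also determine exactly which strictly convex $C^1$ norms on $\R^n$, $n\geq 3$, admit such a bound.
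\end{abstract}

\maketitle

\section{Introduction}

A \emph{semi-dispersing billiard} is given by finitely many convex subsets, called \emph{walls}, of a space with geodesics. A trajectory follows geodesics outside the walls and is reflected whenever it meets one. The basic example is a system of hard balls. The basic question, which goes back to Sinai (see \cite{Si}), is whether the number of reflections can be bounded independently of the trajectory.

In Euclidean space, Vaserstein \cite{Va} and Galperin \cite{Ga} showed that reflections cannot accumulate. A uniform bound was found by Burago, Ferleger and Kononenko \cite{BFK}, for nondegenerate billiards on Riemannian manifolds. They glue copies of the manifold along the walls and apply Reshetnyak's theorem, which gives the glued space an upper curvature bound in the sense of Alexandrov.

That proof is unavailable in Finsler geometry, since a non-Euclidean normed space has no such curvature bound. Barinov and Ivanov \cite{BI} discuss this obstacle, and recently proved that in a normed space a trajectory of finite length has finitely many reflections. Finiteness in a polyhedral angle is studied further by Barinov \cite{Ba}. The theorem of \cite{BI} gives no estimate for the number of reflections. To our knowledge, no uniform bound for general convex walls was known for any non-Euclidean norm.

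In this paper, we prove the uniform bound on all Finsler manifolds. We do not construct a Finsler version of Alexandrov geometry. Instead we adapt the argument by which Bosch \cite{Bo} bounds the number of singular points of a stationary geodesic network.

\subsection{Main Theorems}
Precise definitions are given in Section \ref{sec:billiards}. Roughly, a billiard is \emph{$A$-nondegenerate} if a point within distance $d$ of several walls is within distance $Ad$ of their intersection. The example of two tangent discs in the plane shows that some condition of this kind is needed.

\begin{theorem}\label{thm:manifold}
Let $(M,F)$ be a Finsler manifold, not necessarily reversible, and fix a chart centered at $x_0\in M$. There is a constant $C$, depending only on $F$ and the chart, with the following property. If a semi-dispersing billiard with $m$ walls is $A$-nondegenerate at $x_0$, then for some $\epsilon>0$, every trajectory of length at most $\epsilon$ starting within distance $\epsilon$ of $x_0$ has at most $(CA)^{2m}$ reflections.

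Consequently, if $M$ is compact and the billiard is nondegenerate at every point, then a trajectory of length $T$ has at most $C'(1+T)$ reflections, with $C'$ independent of the trajectory.
\end{theorem}

In a normed space the bound is global. Here we allow all the norms considered in \cite{BI}, which are only $C^1$ and strictly convex, and we find exactly which of them satisfy the bound. Let $S$ be the unit sphere of such a norm $F$, and write $\LL a=\nabla F(a)$. We call $F$ \emph{round} if there is a $c>0$ such that
\begin{equation}\label{eq:round}
\ip{\LL a-\LL b}{a-b}\geq c\,|\LL a-\LL b|\,|a-b|\qquad\text{for all }a,b\in S.
\end{equation}

\begin{theorem}\label{thm:normed}
For a Minkowski norm $F$ on $\R^n$, $n\geq3$, the following are equivalent.
\begin{enumerate}
\item $F$ is round.
\item There is a $C=C(F)$ such that every trajectory of every $A$-nondegenerate semi-dispersing billiard with $m$ walls has at most $(CA)^{Cm}$ reflections, whatever its length.
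\item The number of reflections is bounded uniformly over all trajectories of all billiards whose walls are two half-spaces with orthogonal normals.
\end{enumerate}
If $F$ is strongly convex and $n\geq2$, then \textup{(2)} holds with the bound $(CA)^{2m}$.
\end{theorem}

Exponential growth in $m$ occurs already in Euclidean cones \cite{BuI}. The $\ell^p$ norms on $\R^n$ with $n\geq3$, $1<p<\infty$ and $p\neq2$ are not round (see Section \ref{sec:notround}). For these norms, finiteness holds by \cite{BI} but the uniform bound fails.

Theorem \ref{thm:normed} answers Sinai's question for particles with a general kinetic energy. Consider $k$ convex bodies which move in $\R^d$ by translation. The $i$th has momentum $p_i$ and velocity $\nabla h_i(p_i)$, where $h_i$ is smooth, has positive definite Hessian, and has its minimum at $0$. In a collision, two bodies push each other apart along a common normal, conserving the total momentum and the energy $\sum_i h_i(p_i)$. The relativistic energy $h_i(p)=\sqrt{m_i^2+|p|^2}$ is one example.

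\begin{corollary}\label{cor:particles}
The total number of collisions in such a system is bounded by a constant depending only on the bodies, the functions $h_i$ and the energy.
\end{corollary}

\subsection{Paper Organization}
Section \ref{sec:billiards} contains the definitions, and Section \ref{sec:structure} a structure theorem for round norms. In Section \ref{sec:technical} we state a technical theorem which covers manifolds and norms together. Sections \ref{sec:spreads}, \ref{sec:potentials} and \ref{sec:merging} develop the tools for its proof, which is given in Section \ref{sec:global}. Section \ref{sec:notround} constructs trajectories with many reflections for norms which are not round. The main theorems are deduced in Section \ref{sec:final}.

\subsection{Sources of the Ideas}
The plan of the proof is that of \cite{Bo}. There the strands of a network are treated as colliding particles, and everything is measured against the spread $\delta$ of their velocities. If all the strands merge, some collision has strength comparable to $\delta$. A collision potential limits how often this can happen, and between mergers induction on the number of strands applies. Since $\delta$ cancels, the bound is uniform. We follow these steps with walls in place of strands.

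The nondegeneracy condition, its verification for hard balls, and induction on the number of walls come from \cite{BFK}. Our potential for norms is built from the distance momentum of \cite{BI}. Our potential for manifolds is a Weierstrass excess function, which in Euclidean space reduces to a quantity used by Illner \cite{Il}. Condition \eqref{eq:round} is known as $\delta$-monotonicity, and Section \ref{sec:structure} is a version of results of Kovalev and Maldonado \cite{KM} on gradients of convex functions. None of these results is assumed in the proofs below.

\subsection{On the use of AI}
This paper was written by an AI system. No step relies on machine computation.

\section{Finsler Billiards}\label{sec:billiards}

We write $|\cdot|$ and $\ip{\cdot}{\cdot}$ for the Euclidean norm and inner product on $\R^n$, and identify covectors with vectors. The notations $f\lesssim g$ and $f=O(g)$ involve constants which depend only on $F$ (and on the chart, if there is one). They never depend on the walls or the trajectory.

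\begin{definition}
A \emph{Minkowski norm} is a convex, positively homogeneous function $F:\R^n\to\R$ which is positive and $C^1$ away from $0$, and whose unit sphere $S=\{F=1\}$ contains no segment. We do not assume $F(-y)=F(y)$. The norm is \emph{strongly convex} if, away from $0$, it is $C^\infty$ and $F^2$ has positive definite Hessian.
\end{definition}

For $a\in S$ we have $\ip{\LL a}{y}\leq F(y)$, with equality exactly when $y$ is a nonnegative multiple of $a$. For $a,b\in S$ put
\[\beta(a,b)=1-\ip{\LL a}{b}=\ip{\LL a}{a-b}.\]
Then $0<\beta(a,b)\lesssim|a-b|$ for $a\neq b$, and
\begin{equation}\label{eq:betasum}
\beta(a,b)+\beta(b,a)=\ip{\LL a-\LL b}{a-b}.
\end{equation}

\begin{definition}
A \emph{Finsler metric} on a manifold $M$ is a function $F$ on $TM$ which is $C^\infty$ away from the zero section and is a strongly convex Minkowski norm on each tangent space. The \emph{momentum} of a unit vector $v$ at $x$ is the covector $\partial_vF(x,v)$. In a normed space this is $\LL v$.
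\end{definition}

In a chart, geodesics of constant speed solve an equation $c''=G(c,c')$. The function $G(x,v)$ is smooth for $v\neq0$ and positively homogeneous of degree two in $v$. Hence it is $C^1$ everywhere, with $|\partial_xG|\lesssim|v|^2$ and $|\partial_vG|\lesssim|v|$. In a normed space, geodesics are straight lines and $G=0$.

\begin{lemma}\label{lem:short}
Let $z,x$ be sufficiently close to the center of a chart. Then there is a unique geodesic $c$ with small initial velocity such that $c(0)=z$ and $c(1)=x$. It satisfies $|c'|\lesssim|x-z|$. Its final velocity $Y_z(x)=c'(1)$ is $C^1$ in $x$, and
\[DY_z(x)=\mathrm{Id}+O(|x-z|),\qquad DY_z(x)\,Y_z(x)=Y_z(x)+G(x,Y_z(x)).\]
\end{lemma}

\begin{proof}
By the variational equation, the derivatives of $c(1)$ and of $c'(1)$ with respect to $\xi=c'(0)$ are both $\mathrm{Id}+O(|\xi|)$. The inverse function theorem gives all the claims but the last. For the last, homogeneity gives $Y_z(c(s))=s\,c'(s)$, and we differentiate at $s=1$.
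\end{proof}

We call this curve, or any increasing affine reparametrization of it, the \emph{short geodesic} from $z$ to $x$.

\begin{definition}
A \emph{semi-dispersing billiard} is a collection of closed sets $B_1,\dots,B_m$, the \emph{walls}. In a normed space we require each wall to be convex. In a manifold we require that every point have a neighborhood $V$ such that, for all $z,x\in B_i\cap V$, the short geodesic from $z$ to $x$ lies in $B_i$. The \emph{table} is the closure of the complement of $\bigcup_iB_i$.
\end{definition}

\begin{definition}
A \emph{trajectory} is a unit speed, piecewise geodesic curve $\gamma$ in the table, defined on a compact interval. Its velocity jumps at finitely many interior times, called \emph{reflections}. Each reflection $t$ is assigned a wall $B_i$ containing $\gamma(t)$. We require that the jump $\nu$ of the momentum satisfy $\ip{\nu}{\xi}\leq0$ whenever $\xi$ is the initial velocity of a $C^1$ curve in $B_i$ starting at $\gamma(t)$.
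\end{definition}

For a smooth wall this says that $\nu$ is an outer conormal, which is the usual reflection law (see \cite{GT}, \cite{BI}). We do not need the walls to be smooth. A uniform bound for trajectories in this sense also excludes the accumulation of reflections, since it applies to every compact piece of a longer motion.

If $\gamma$ is a trajectory for $F$, then $t\mapsto\gamma(-t)$ is a trajectory for the reversed metric $F(x,-v)$, with the same walls and the same jumps $\nu$. Reversal preserves roundness. All constants below are chosen to work for both metrics.

\begin{definition}
Write $B_I=\bigcap_{i\in I}B_i$, and let $A\geq1$. A billiard in a normed space is \emph{$A$-nondegenerate} if its walls have a common point and
\begin{equation}\label{eq:nondeg}
\dist(y,B_I)\leq A\max_{i\in I}\dist(y,B_i)
\end{equation}
for every nonempty $I$ and every $y$ in the table. A billiard in a manifold is \emph{$A$-nondegenerate at $x_0$} if \eqref{eq:nondeg} holds for every nonempty set $I$ of walls containing $x_0$ and every $y$ in the table near $x_0$. Distances are Euclidean, and in a manifold are measured in a chart.
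\end{definition}

For example, suppose the walls are smooth and $0$ is not in the convex hull of their outer unit normals at $x_0$. Then some fixed direction points strictly into all these walls, and moving $y$ in that direction gives \eqref{eq:nondeg} for some $A$.

\section{A Structure Theorem}\label{sec:structure}

In this section $F$ is a round Minkowski norm on $\R^n$, $n\geq3$. A strongly convex norm has $\beta(a,b)$ comparable to $|a-b|^2$. The following substitute holds for all round norms.

\begin{theorem}[Structure Theorem]\label{thm:structure}
There is a $\kappa\geq1$ such that if $a,b,a',b'\in S$ lie in a set of diameter at most $s$, then
\[|a-b|^\kappa\,\beta(a',b')\lesssim s^{\kappa-1}\,|a'-b'|\,\beta(a,b).\]
\end{theorem}

Fix $a\in S$ and let $T=\{y:\ip{\LL a}{y}=0\}$. All constants will be uniform in $a$. For $y\in T$ with $|y|\leq1$, put
\[\psi(y)=F(a+y)-1,\qquad\omega(y)=\frac{a+y}{F(a+y)}.\]
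The function $\psi$ is convex, $C^1$ and nonnegative, with $\psi(0)=0$. Its gradient is the projection of $\LL\omega(y)$ onto $T$. The map $\omega$ has inverse $b\mapsto b/\ip{\LL a}{b}-a$. So it is bi-Lipschitz, and its image contains a ball in $S$ of fixed radius about $a$. Direct computation gives
\begin{equation}\label{eq:bregman}
D(y,y'):=\psi(y')-\psi(y)-\ip{\nabla\psi(y)}{y'-y}=F(a+y')\,\beta(\omega(y),\omega(y')).
\end{equation}
Add this to the same identity with $y$ and $y'$ exchanged, and use $F(a+y)\geq1$, \eqref{eq:betasum} and \eqref{eq:round}. We obtain a $\lambda>0$ such that
\begin{equation}\label{eq:monotone}
\ip{\nabla\psi(y)-\nabla\psi(y')}{y-y'}\geq\lambda\,|\nabla\psi(y)-\nabla\psi(y')|\,|y-y'|.
\end{equation}
Let $\theta=e^{-\pi/\lambda}$. First we show that the sublevel sets of $D(y_0,\cdot)$ are comparable to balls.

\begin{lemma}\label{lem:spiral}
If $|y_0|+|y-y_0|\leq1$ and $|y'-y_0|\leq\theta|y-y_0|$, then $D(y_0,y')\leq D(y_0,y)$.
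\end{lemma}

\begin{proof}
We may assume $y'\neq y_0$. Since $\dim T\geq2$ and $\lambda\log(1/\theta)=\pi$, we can join $y'$ to $y$ by a curve $y_0+\rho\,e(\rho)$, where $\rho$ increases, $|e(\rho)|=1$ and $|e'(\rho)|\leq\lambda/\rho$. Put $\zeta=\nabla\psi(y_0+\rho e)-\nabla\psi(y_0)$. By \eqref{eq:monotone}, the derivative of $D(y_0,\cdot)$ along the curve is $\ip{\zeta}{e+\rho e'}\geq\lambda|\zeta|-\lambda|\zeta|=0$.
\end{proof}

Next we deduce that $\psi$ grows at most polynomially. Let $\Psi(\rho)=\max_{|y|\leq\rho}\psi(y)$.

\begin{lemma}\label{lem:doubling}
There is a $\kappa\geq1$ such that $\Psi(\rho)\lesssim(\rho/|y|)^\kappa\,\psi(y)$ whenever $0<|y|\leq\rho\leq\theta/2$.
\end{lemma}

\begin{proof}
Let $e=y/|y|$ and $g(r)=\psi(re)$. For $0<r\leq\frac12$, convexity of $g$ and Lemma \ref{lem:spiral} give
\[\tfrac{\theta r}{2}\left(g'\big((1+\tfrac\theta2)r\big)-g'(r)\right)\leq D\big(re,(1+\theta)re\big)\leq D(re,0)\leq r\,g'(r).\]
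Thus $g'((1+\frac\theta2)r)\leq(1+\frac2\theta)g'(r)$. Iterating, there is a $\kappa\geq1$ with $g'(r')\lesssim(r'/r)^{\kappa-1}g'(r)$ for $0<r\leq r'\leq\frac12$. Apply this to $tr$ and $tr'$, and integrate over $t\in(0,1)$, to get $g(r')\lesssim(r'/r)^\kappa g(r)$. Finally, Lemma \ref{lem:spiral} with $y_0=0$ gives $\Psi(\rho)\leq g(\rho/\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
We may assume $a\neq b$. First suppose that $s\leq s_0$, for a small constant $s_0$. Then $b=\omega(y)$, $a'=\omega(y')$ and $b'=\omega(y'')$, where $y,y',y''$ have length at most $\rho=Cs\leq\theta/4$. As $\psi$ is convex and nonnegative, $|\nabla\psi|\leq\Psi(2\rho)/\rho$ on the ball of radius $\rho$. By \eqref{eq:bregman} and Lemma \ref{lem:doubling},
\[\beta(a',b')\leq D(y',y'')\lesssim\frac{|a'-b'|}{s}\,\Psi(2\rho)\lesssim\frac{|a'-b'|}{s}\left(\frac{s}{|a-b|}\right)^\kappa\beta(a,b).\]

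Now suppose that $s>s_0$. Since $\beta(a',b')\lesssim|a'-b'|$, it suffices to show that $\beta(a,b)\gtrsim|a-b|^\kappa$. By compactness, $\beta$ is bounded below on pairs at any fixed positive distance. This settles the case $|a-b|\geq s_0$, and shows that $\Psi(\theta/2)\gtrsim1$. The case $|a-b|<s_0$ then follows from Lemma \ref{lem:doubling} with $\rho=\theta/2$.
\end{proof}

\section{Main Technical Theorem}\label{sec:technical}

From here through Section \ref{sec:global}, $\gamma$ is a trajectory in one of two settings. Each comes with a set $V$ and an exponent $\alpha\in(0,1]$.

\begin{definition}
In the \emph{normed setting}, $F$ is a round Minkowski norm on $V=\R^n$, $n\geq3$, and $\alpha=1/\kappa$ with $\kappa$ as in Theorem \ref{thm:structure}.

In the \emph{chart setting}, $F$ is a Finsler metric near $0\in\R^n$, and $\alpha=1$. We fix a small $\epsilon_0\leq1$ depending only on $F$, and $V$ is a ball about $0$ of radius at most $\epsilon_0$. The trajectory lies in $V$ and has length at most $\epsilon_0$. Each wall contains the short geodesic from any of its points in $V$ to any other.
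\end{definition}

\begin{theorem}\label{thm:technical}
Suppose that $\gamma$ reflects from at most $m$ walls. Suppose also that for every nonempty set $I$ of these walls and every time $t$, there is a point $z\in B_I\cap V$ with
\begin{equation}\label{eq:along}
|\gamma(t)-z|\leq A\max_{i\in I}\dist(\gamma(t),B_i).
\end{equation}
Then $\gamma$ has at most $(CA)^{2m/\alpha}$ reflections, where $C$ depends only on $F$.
\end{theorem}

\section{Spreads}\label{sec:spreads}

The reflections of $\gamma$ may be arbitrarily weak compared with the bending of geodesics in the chart. We therefore subtract this bending before measuring them.

\begin{definition}
Let $t_0$ be the initial time of $\gamma$. The \emph{reduced velocity} is
\[\tilde v(t)=\gamma'(t)-\int_{t_0}^tG(\gamma,\gamma').\]
The \emph{spread} $\spr(J)$ of a closed interval $J$ is the diameter of the set of one-sided values $\tilde v(t\pm)$, over all $t\in J$ in the domain of $\gamma$. The empty set has diameter $0$.
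\end{definition}

The reduced velocity is constant between reflections and has the same jumps as $\gamma'$. In the normed setting it equals $\gamma'$. Spreads are unchanged by time reversal, and always satisfy $\spr(J)\lesssim1$. If $J$ and $J'$ share a point, then $\spr(J\cup J')\leq\spr(J)+\spr(J')$.

The next lemma says that a trajectory of small spread is close to a geodesic.

\begin{lemma}\label{lem:compare}
Let $s<s'$ be times, and let $z\in V$ satisfy $|\gamma(s)-z|\leq s'-s$. Let $c:[s,s']\to\R^n$ be the short geodesic from $z$ to $\gamma(s')$. Then for all $t\in[s,s']$,
\[|\gamma'(t\pm)-c'(t)|\leq2\left(\frac{|\gamma(s)-z|}{s'-s}+\spr([s,s'])\right).\]
\end{lemma}

\begin{proof}
Put $y=\gamma-c$, and let $\mu$ be the supremum of the left side. We have $|c'|\lesssim1$ by Lemma \ref{lem:short}, and $|y|\leq(s'-s)\mu$ because $y(s')=0$. For any two times,
\[y'(t)-y'(t')=\tilde v(t)-\tilde v(t')+\int_{t'}^t\big(G(\gamma,\gamma')-G(c,c')\big).\]
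The integral vanishes in the normed setting. In the chart setting it is $O(\epsilon_0\mu)$, hence at most $\mu/2$ if $\epsilon_0$ is small. So the values of $y'$ form a set of diameter at most $\spr([s,s'])+\mu/2$. Their mean has length $|\gamma(s)-z|/(s'-s)$, and the lemma follows.
\end{proof}

\section{Collision Potentials}\label{sec:potentials}

In this section $0$ is a time in the domain of $\gamma$ which is not a reflection, and $z\in V$ lies in every wall from which $\gamma$ reflects. For $\tau>0$ we write
\[f=|\gamma(0)-z|,\qquad\sigma=\frac f\tau+\spr([0,\tau]).\]
Our aim is to show that the motion during $[0,\tau]$ controls the whole future of the trajectory.

\begin{proposition}[Decay of the Spread]\label{prop:decay}
For all $0<\tau\leq t$,
\begin{equation}\label{eq:decay}
\spr([t,\infty))\lesssim\sigma\left(\frac\tau t\right)^\alpha.
\end{equation}
\end{proposition}

In each setting we use a potential which measures how far $\gamma$ is from moving directly away from $z$. Convexity of the walls ensures that no reflection can increase it. We may assume that $\tau$ is in the domain of $\gamma$, as otherwise the left side of \eqref{eq:decay} vanishes.

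\begin{lemma}\label{lem:normedpotential}
In the normed setting, there is an $\eta>0$ such that \eqref{eq:decay} holds whenever $f\leq\eta\tau$.
\end{lemma}

\begin{proof}
Write $v=\gamma'$, $r=F(\gamma-z)$ and $Q=\ip{\LL v}{\gamma-z}$. The function $Q$ is the distance momentum of \cite{BI}. Between reflections $Q'=1$. At a reflection, the segment from $\gamma$ to $z$ lies in the wall, so $Q$ jumps by $\ip{\nu}{\gamma-z}\geq0$. Thus $Q-t$ is nondecreasing. By the triangle inequality $r-t$ is nonincreasing. Hence the potential
\[\Phi=r-Q\]
is nonincreasing. Moreover $Q\leq r$, and both are $O(f)$ at time $0$. So if $\eta$ is small, then $t/2\leq r(t)\leq2t$ for $t\geq\tau$.

Let $u=(\gamma-z)/r\in S$, so that $\Phi=r\,\beta(v,u)$. Put $a'=v(\tau-)$ and $b'=u(\tau)$. For $t\geq\tau$, monotonicity of $\Phi$ gives
\begin{equation}\label{eq:betadecay}
\beta(v(t\pm),u(t))\leq\frac{4\tau}{t}\,\beta(a',b').
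\end{equation}
The vector $(\gamma(\tau)-z)/\tau$ is within $\sigma$ of $a'$, and $b'$ is its radial projection to $S$. Therefore $|a'-b'|\lesssim\sigma$.

Let $s$ be the diameter of the set of all $u(t)$ and $v(t\pm)$ with $t\geq\tau$. By \eqref{eq:betadecay} and Theorem \ref{thm:structure},
\begin{equation}\label{eq:vu}
|v(t\pm)-u(t)|\lesssim s^{1-\alpha}\sigma^\alpha\left(\frac\tau t\right)^\alpha.
\end{equation}
(If $a'=b'$, the left side vanishes by \eqref{eq:betadecay}.) The function $u$ is continuous. Between reflections $r'=1-\beta(u,v)$, so
\[|u'|=\frac{|v-u+\beta(u,v)u|}{r}\lesssim\frac{|v-u|}{t}.\]
Integrate this from $t$ onward, using \eqref{eq:vu}. We find that all values of $u$ and $v$ from time $t$ onward lie in a set of diameter $O(s^{1-\alpha}\sigma^\alpha(\tau/t)^\alpha)$. For $t=\tau$ this reads $s\lesssim s^{1-\alpha}\sigma^\alpha$, so $s\lesssim\sigma$. Substituting back gives \eqref{eq:decay}.
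\end{proof}

\begin{lemma}\label{lem:chartpotential}
In the chart setting, \eqref{eq:decay} holds whenever $f\leq\tau$.
\end{lemma}

\begin{proof}
For $t\geq\tau$ let
\[X(t)=\frac{Y_z(\gamma(t))}{t},\qquad w(t)=\gamma'(t)-X(t).\]
Thus $X(t)$ is the final velocity of the short geodesic which leaves $z$ at time $0$ and reaches $\gamma(t)$ at time $t$. Since $|\gamma(t)-z|\lesssim t$, both $X$ and $w$ are $O(1)$. By Lemma \ref{lem:compare}, $|w(\tau\pm)|\leq2\sigma$.

Between reflections, Lemma \ref{lem:short} and the homogeneity of $G$ give
\[X'=\frac{DY_z\,w}{t}+\frac{DY_z\,X-X}{t}=\frac{DY_z\,w}{t}+G(\gamma,X).\]
Now $DY_z=\mathrm{Id}+O(t)$ and $G(\gamma,\gamma')-G(\gamma,X)=O(|w|)$. Therefore
\begin{equation}\label{eq:w}
w'=-\frac wt+O(|w|).
\end{equation}

Let $L=F^2/2$. For a unit vector $v$ at $x$, with momentum $p=\partial_vL(x,v)$, define
\[\Gamma(x,v,w)=L(x,v-w)-L(x,v)+\ip{\partial_vL(x,v)}{w}=L(x,v-w)-\ip{p}{v-w}+\tfrac12.\]
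Our potential is $\Phi=\Gamma(\gamma,\gamma',w)$. The Hessian of $L$ in $v$ is bounded above and below, so $\Phi$ is comparable to $|w|^2$.

At a reflection, $v-w=X$ does not change, so $\Phi$ jumps by $-\ip{\nu}{X}$. The short geodesic from $z$ to $\gamma(t)$ lies in the wall. Traversed backward, it is a curve in the wall with initial velocity $-X$. Hence $\ip{\nu}{X}\geq0$, and $\Phi$ does not increase.

Between reflections we differentiate the first expression for $\Gamma$, which is $C^1$. For unit $v$ and $w=O(1)$, we have
\[\partial_x\Gamma,\ \partial_v\Gamma=O(|w|^2),\qquad\partial_w\Gamma=O(|w|),\qquad\ip{\partial_w\Gamma}{w}=2\Gamma+O(|w|^3).\]
Indeed, for small $w$ these follow from Taylor's formula, and for $|w|$ bounded below they are trivial. Also $\ip{\partial_w\Gamma}{w}\geq\Gamma$, because $\Gamma$ is convex in $w$ and vanishes at $w=0$. Since $\gamma'$ and $\gamma''$ are $O(1)$, equation \eqref{eq:w} yields $\Phi'=-\ip{\partial_w\Gamma}{w}/t+O(\Phi)$. So we have both
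\[\Phi'\leq\left(-\frac1t+C\right)\Phi\qquad\text{and}\qquad\Phi'\leq\left(-\frac2t+\frac{C|w|}{t}+C\right)\Phi.\]
As $t\leq1$, the first inequality gives $|w(t)|\lesssim|w(\tau-)|(\tau/t)^{1/2}$. Hence $\int_\tau|w|\,dt/t\lesssim1$. The second inequality then gives $|w(t\pm)|\lesssim\sigma\tau/t$.

Finally, $\tilde v-w$ is continuous, and by \eqref{eq:w} its derivative is $O(|w|/t)$. Thus
\[\spr([t,\infty))\lesssim\sup_{t'\geq t}|w(t'\pm)|+\int_t\frac{|w(t')|}{t'}\,dt'\lesssim\frac{\sigma\tau}{t}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:decay}]
Put $\eta=1$ in the chart setting. By the two lemmas, only the case $f>\eta\tau$ remains. Let $\tau'=f/\eta>\tau$. We claim that $\spr([t,\infty))\lesssim(\tau'/t)^\alpha$ for all $t>0$. For $t<\tau'$ this holds because spreads are $O(1)$. For $t\geq\tau'$ it follows from the lemmas applied with $\tau'$, whose value of $\sigma$ is $O(1)$. To conclude, note that $(\tau'/\tau)^\alpha\leq\tau'/\tau\lesssim\sigma$.
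\end{proof}

\section{Rounds and Merging}\label{sec:merging}

In this section $\gamma$ satisfies the hypotheses of Theorem \ref{thm:technical}. Let $I$ be the set of walls from which it reflects, and assume $I\neq\varnothing$. Let $\delta$ be the spread of its whole domain. Then $\delta>0$.

\begin{definition}
A \emph{round} is a compact time interval whose endpoints are not reflections, and during which $\gamma$ reflects from every wall in $I$.
\end{definition}

Rounds play the part of the complete mergers of \cite{Bo}. We show that two consecutive rounds always carry a definite fraction of the total spread.

\begin{proposition}\label{prop:merging}
There is a constant $C_1\geq1$, depending only on $F$, with the following property. Let $J$ and $J'$ be rounds, with $J$ ending and $J'$ beginning at time $a$. Let $\tau$ be the smaller of their lengths, and let $\delta'=\spr(J\cup J')$. Then for all $t\geq\tau$,
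\begin{equation}\label{eq:tails}
\max\big\{\spr((-\infty,a-t]),\ \spr([a+t,\infty))\big\}\leq C_1A\,\delta'\left(\frac\tau t\right)^\alpha.
\end{equation}
Consequently,
\begin{equation}\label{eq:strong}
\delta'\geq\frac{\delta}{3C_1A}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $i\in I$, and choose reflections $s\in J$ and $s'\in J'$ from the wall $B_i$. The short geodesic $c:[s,s']\to\R^n$ from $\gamma(s)$ to $\gamma(s')$ lies in $B_i$. By Lemma \ref{lem:compare} we have $|\gamma'-c'|\leq2\delta'$, and $\gamma-c$ vanishes at both ends. Hence
\[\dist(\gamma(a),B_i)\leq|\gamma(a)-c(a)|\leq2\delta'\min(a-s,s'-a)\leq2\delta'\tau.\]
By \eqref{eq:along} there is a $z\in B_I\cap V$ with $|\gamma(a)-z|\leq2A\delta'\tau$. Also $[a-\tau,a+\tau]\subset J\cup J'$. So Proposition \ref{prop:decay} applies, with time measured from $a$ and with $\sigma\leq3A\delta'$, both to $\gamma$ and to its time reversal. This proves \eqref{eq:tails}.

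For \eqref{eq:strong}, cut the domain at $a-\tau$ and $a+\tau$, and use \eqref{eq:tails} with $t=\tau$. We get $\delta\leq C_1A\delta'+\delta'+C_1A\delta'\leq3C_1A\delta'$.
\end{proof}

\section{The Global Argument}\label{sec:global}

We now prove Theorem \ref{thm:technical}, beginning with an outline.

\begin{proof}[Proof sketch]
Cut the trajectory into consecutive rounds, each ending just after the reflection which completes it. Before that reflection one wall is unused, so induction controls each round. It remains to count the rounds. Every two consecutive rounds have spread at least a fixed fraction of $\delta$. But the potential based at the shortest round shows that the spread is below this fraction outside a bounded multiple of that round's length. Only boundedly many rounds fit in so short a time.
\end{proof}

\begin{proof}
Every sub-arc of $\gamma$ whose endpoints are not reflections also satisfies the hypotheses of the theorem. Let $P(l)$ be the largest number of reflections on such a sub-arc which uses at most $l$ walls. Then $P(0)=0$. Put
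\[j=\left\lceil(4C_1^2A^2)^{1/\alpha}\right\rceil.\]
We claim that for $l\geq1$,
\begin{equation}\label{eq:recursion}
P(l)+1\leq(2j+3)\,(P(l-1)+1).
\end{equation}
This gives $P(m)\leq(2j+3)^m\leq(CA)^{2m/\alpha}$, as required.

To prove the claim, it suffices to consider a sub-arc which uses exactly $l$ walls. Rename it $\gamma$, and define $I$, $\delta$ and rounds for it as in Section \ref{sec:merging}. Let $a_0$ be its initial time. Suppose $a_{i-1}$ has been defined. If some wall in $I$ is not used after $a_{i-1}$, we stop. Otherwise, consider the first reflection by which all walls in $I$ have been used since $a_{i-1}$. Choose $a_i$ after this reflection and before the next one, if there is a next one.

This produces rounds $J_i=[a_{i-1},a_i]$ for $1\leq i\leq N$. Before its last reflection, each round uses at most $l-1$ walls, and so does the part of $\gamma$ after $a_N$. Thus $\gamma$ has at most
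\[N(P(l-1)+1)+P(l-1)\]
reflections, and \eqref{eq:recursion} follows once we show that $N\leq2j+2$.

We may assume $N\geq2$. Let $\tau$ be the length of the shortest round, and let $a=a_k$ be an endpoint which it shares with another round. Suppose that $N-k\geq j+2$. Every round has length at least $\tau$, so the rounds $J_{k+j+1}$ and $J_{k+j+2}$ lie in $[a+j\tau,\infty)$. Apply \eqref{eq:tails} to the rounds $J_k$ and $J_{k+1}$, whose spread is at most $\delta$. We obtain
\[\spr(J_{k+j+1}\cup J_{k+j+2})\leq C_1A\,\delta\,j^{-\alpha}\leq\frac{\delta}{4C_1A}.\]
Since $\delta>0$, this contradicts \eqref{eq:strong} for the rounds $J_{k+j+1}$ and $J_{k+j+2}$. Hence $N-k\leq j+1$. The same argument backward in time gives $k\leq j+1$. So $N\leq2j+2$.
\end{proof}

\section{Norms Which Are Not Round}\label{sec:notround}

In this section $F$ is a Minkowski norm on $\R^n$. Let
\[K=\{q:\ip{q}{y}\leq F(y)\text{ for all }y\}\]
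be the dual unit ball. The map $\LL$ is a bijection from $S$ onto $\partial K$, and the only supporting hyperplane of $K$ at $\LL a$ is $\{q:\ip{q}{a}=1\}$. We first show that if roundness fails, then $K$ has long thin plane sections.

\begin{lemma}\label{lem:thin}
Suppose that $F$ is not round. For every $\epsilon>0$ there are orthonormal vectors $e_1,e_2$, a point $q_0$ and a length $\ell>0$ such that $q_0$ and $q_1=q_0+\ell e_1$ are interior points of $K$, and
\begin{equation}\label{eq:thin}
q_0+se_1+he_2\in K\quad\Longrightarrow\quad|h|\leq\epsilon(\ell+|s|).
\end{equation}
\end{lemma}

\begin{proof}
There is a sequence of pairs $a\neq b$ in $S$ for which
\[\mu:=\ip{\LL a-\LL b}{a-b}=o\big(|\LL a-\LL b|\,|a-b|\big).\]
Throughout, $o(\cdot)$ refers to this sequence. Note that $\mu>0$ by \eqref{eq:betasum}, and that $\mu=o(|a-b|)$ and $\mu=o(|\LL a-\LL b|)$.

Let $\bar a=(a+b)/2$ and $\Pi=\{q:\ip{q}{\bar a}=1-\mu\}$. By \eqref{eq:betasum}, both $\ip{\LL a}{\bar a}$ and $\ip{\LL b}{\bar a}$ lie in $[1-\mu/2,1]$. So multiplying $\LL b$ and $\LL a$ by suitable factors in $[1-\mu,1)$ gives points $q_0,q_1\in\Pi$ in the interior of $K$. Put $\ell=|q_1-q_0|$ and $e_1=(q_1-q_0)/\ell$. Then $\ell=(1+o(1))|\LL a-\LL b|$.

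If $q\in K\cap\Pi$, then $\ip{q}{a}$ and $\ip{q}{b}$ are at most $1$ and have sum $2-2\mu$. Hence
\begin{equation}\label{eq:slab}
|\ip{q}{a-b}|\leq2\mu.
\end{equation}
Write $a-b=t\bar a+\zeta$ with $\zeta\perp\bar a$. Pairing with $\LL a$ gives $|t|\lesssim\mu+|\zeta|$. Since $\mu=o(|a-b|)$, it follows that $|\zeta|\gtrsim|a-b|$. Let $e=\zeta/|\zeta|$. For $q\in K\cap\Pi$ we have $q-q_0\perp\bar a$, so \eqref{eq:slab} gives
\[|\ip{q-q_0}{e}|\leq\frac{4\mu}{|\zeta|}=o(\ell).\]
Taking $q=q_1$ shows that $\ip{e_1}{e}=o(1)$. Let $e_2$ be the unit vector in the span of $e_1$ and $e$ which is orthogonal to $e_1$ and has $\ip{e_2}{e}=1-o(1)$. The plane through $q_0$ spanned by $e_1,e_2$ lies in $\Pi$. So if $q_0+se_1+he_2\in K$, then $|h|\leq o(1)(\ell+|s|)$, uniformly in $s$. Far enough along the sequence, this is \eqref{eq:thin}.
\end{proof}

\begin{proposition}\label{prop:many}
If $F$ is not round, then billiards whose walls are two half-spaces with orthogonal normals have trajectories with arbitrarily many reflections.
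\end{proposition}

\begin{proof}
Take a small $\epsilon$, and the data of Lemma \ref{lem:thin}. Let $n_\pm=e_1\pm e_2$, and take the walls $B_\pm=\{x:\ip{n_\pm}{x}\leq0\}$.

We first describe one reflection. Suppose the trajectory reaches $B_\pm$ with velocity $v$, where $\ip{n_\pm}{v}<0$. The ray from $\LL v$ in the direction $n_\pm$ enters the interior of $K$, and leaves $K$ at a point $\LL v^+$. Then $v^+$ is the reflected velocity. We have $\ip{n_\pm}{v^+}>0$, because $\ip{\LL v^+-\LL v}{v^+}=\beta(v,v^+)>0$.

Let $p_0=\LL v_0$ be the point where the ray from $q_0$ in the direction $-n_+$ leaves $K$. As $q_0$ is interior, $\ip{q_0-p_0}{v_0}<0$, that is, $\ip{n_+}{v_0}<0$. Start the trajectory with velocity $v_0$, so that it first meets $B_+$ at a point outside $B_-$. After $i$ reflections its momentum has the form
\[p_i=\LL v_i=q_0+s_ie_1+h_ie_2,\qquad\text{with}\quad s_{i+1}-s_i=|h_{i+1}-h_i|.\]

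Suppose that $i\geq1$ and $|s_i|\leq\ell/2$. By \eqref{eq:thin}, $|h_i|\leq2\epsilon\ell\leq\ell-s_i$. So $q_1-p_i$ is a nonnegative combination of $n_+$ and $n_-$. As $q_1$ is interior, $\ip{q_1-p_i}{v_i}<0$. The normal of the wall just hit pairs positively with $v_i$, so the other normal pairs negatively with $v_i$. Thus the trajectory goes on to hit the other wall, at a point outside the first, and is reflected again.

Finally, $s_0=h_0$, so \eqref{eq:thin} gives $|s_0|\leq2\epsilon\ell$. While $|s_i|\leq\ell/2$, it also gives
\[0\leq s_{i+1}-s_i\leq|h_i|+|h_{i+1}|\leq3\epsilon\ell+\epsilon(s_{i+1}-s_i),\]
so that $s_{i+1}-s_i\leq4\epsilon\ell$. Hence there are at least $1/(10\epsilon)$ reflections, for small $\epsilon$.
\end{proof}

To see that the $\ell^p$ norm is not round for $p\neq2$ and $n\geq3$, let $b=(2^{-1/p},2^{-1/p},0,\dots,0)$. For small $s>0$, let $a\in S$ be obtained from $b$ by setting the third coordinate equal to $s$, increasing the first by $s^{p/2}$, and decreasing the second as needed. Then $\ip{\LL a-\LL b}{a-b}$ is comparable to $s^p$. But $|a-b|\gtrsim s+s^{p/2}$ and $|\LL a-\LL b|\gtrsim s^{p-1}+s^{p/2}$. So \eqref{eq:round} fails as $s\to0$.

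\section{Proofs of the Main Theorems}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:manifold}]
Choose a ball $V$ about $x_0=0$, of radius at most $\epsilon_0$, which meets only the walls containing $x_0$. Take it small enough that \eqref{eq:nondeg} and the convexity of the walls hold in $V$. For small $\epsilon$, a trajectory as in the statement lies in the concentric ball of one third the radius. Each $B_I$ under consideration contains $x_0$, so a point of $B_I$ nearest to $\gamma(t)$ lies in $V$. Thus \eqref{eq:along} holds, and Theorem \ref{thm:technical} applies in the chart setting, with $\alpha=1$.

If $M$ is compact, cover it by finitely many of the resulting neighborhoods. Then cut the trajectory into $O(1+T)$ pieces, each shorter than all the corresponding values of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normed}]
The implication (1)$\Rightarrow$(2) is Theorem \ref{thm:technical} in the normed setting. Two half-spaces with orthogonal normals form a $\sqrt2$-nondegenerate billiard, so (2)$\Rightarrow$(3). Proposition \ref{prop:many} gives (3)$\Rightarrow$(1).

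Now let $F$ be strongly convex, so that it is a Finsler metric on $\R^n$. Translate a common point of the walls to $0$. Homotheties preserve trajectories, convexity and the constant $A$. So we may shrink any given trajectory until it has length at most $\epsilon_0$ and lies in the ball of radius $\epsilon_0/3$. As in the previous proof, Theorem \ref{thm:technical} then applies in the chart setting, and gives the bound $(CA)^{2m}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:particles}]
We may assume that $k\geq2$, and that the energy $E$ exceeds its minimum, since otherwise nothing moves. The set $\{p\in\R^{kd}:\sum_ih_i(p_i)\leq E\}$ is a smooth convex body with positive curvature, containing $0$ in its interior. Its support function $F$ is therefore a strongly convex Minkowski norm. If $v$ is the velocity of the system when its momentum is $p$, then $\nabla F(v)=p$.

Write the $i$th body as $x_i+K_i$, with $0$ in the interior of $K_i$, and let $K_{ij}=K_j-K_i$. The walls are the convex sets $B_{ij}=\{x:x_i-x_j\in K_{ij}\}$, which all contain $0$. In a collision of $i$ and $j$, the momentum jumps by an outer normal to $B_{ij}$. So the motion, parametrized with unit speed for $F$, is a trajectory of this billiard.

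It remains to check nondegeneracy, which we do as in \cite{BFK}. Choose $\rho,R>0$ so that every $K_{ij}$ contains the ball of radius $\rho$ about $0$ and lies in the ball of radius $R$. Let $I$ be a set of pairs, viewed as a graph on the bodies, and suppose $\dist(y,B_{ij})\leq t$ for all $ij\in I$. Then $y_i-y_j\in\lambda K_{ij}$ for these pairs, where $\lambda=1+\sqrt2\,t/\rho$. Shrink each connected component of the graph by the factor $1/\lambda$ about one of its points $y_i$. The result lies in $B_I$, and each body has moved by at most
\[(1-1/\lambda)\,k\lambda R=\sqrt2\,kRt/\rho.\]
Thus \eqref{eq:nondeg} holds with $A=\sqrt2\,k^{3/2}R/\rho$, and Theorem \ref{thm:normed} bounds the number of collisions.
\end{proof}

\end{document}
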